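\documentclass[11pt]{amsart}

\usepackage{amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Cr}{cr}

\title[A polycyclic Kan--Thurston theorem]{A Kan--Thurston theorem\\
for virtually polycyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which spaces agree, in every finite range of degrees, with a
plus construction on a virtually polycyclic group. They are the spaces with
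virtually polycyclic fundamental group and finitely generated homotopy groups.
In particular \emph{every} simply connected finite complex has, up to any given
degree, the integral homology of a closed infra-solvmanifold. The proof rests on
a \emph{splitting principle for $k$-invariants}, which trades a homotopy group
for one of lower degree without changing homology in the range.
\end{abstract}

\maketitle

\small
\tableofcontents
\normalsize

\setcounter{section}{-1}
\section{Introduction}

By the theorem of Kan and Thurston \cite{KT}, every connected space is a plus
construction on the classifying space of a discrete group. For a finite complex,
the group can be chosen to have a finite classifying space \cite{BDH, Ma}, to be
a duality group \cite{Ha}, or to act geometrically on a CAT(0) cube complex
\cite{Le}. These groups are assembled by amalgamation and in general contain
non-abelian free subgroups. For groups without such subgroups, the results we
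know concern particular homotopy types, such as those of the infinite symmetric
group \cite{BP}, of $GL_\infty(\F_q)$ \cite{Qu} and of central quotients of
McLain groups \cite{Be}, or the rational homology of particular flat manifolds
\cite{Sz}. In this paper we solve the realization problem for
\emph{virtually polycyclic} groups in every finite range of degrees.

\subsection{Main results}

Call a space \emph{$n$-acyclic} if it is connected and its integral homology
vanishes in degrees $1,\dots,n$. Call a map $n$-acyclic if its homotopy fiber is.
We write $P_nY$ for the $n$-th Postnikov section of $Y$.

\begin{thm} \label{t:main}
For a connected CW complex $Y$ the following are equivalent.
\begin{enumerate}
\item[(a)] The group $\pi_1Y$ is virtually polycyclic, and $\pi_iY$ is a
finitely generated abelian group for every $i\ge 2$.
\item[(b)] For every $n\ge 1$ there are a closed aspherical manifold $M$ with
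virtually polycyclic fundamental group and an $n$-acyclic map $M\to P_nY$.
\end{enumerate}
In (b) one can take $M$ to be an infra-solvmanifold of positive dimension.
\end{thm}

We spell out what (b) gives. The kernel of $\pi_1M\to\pi_1Y$ is perfect, and the
corresponding plus construction $M^+$ satisfies
\[
 P_n(M^+)\simeq P_nY .
\]
Through degree $n$, therefore, $M$ and $Y$ have the same homology with any local
coefficients from $Y$, and the same cup products and cohomology operations.
Taking for $Y$ a simply connected finite complex, for instance a wedge of Moore
spaces, we obtain the following.

\begin{cor} \label{c:main}
Let $n\ge 2$.
\begin{enumerate}
\item Every simply connected finite complex has the $n$-type of $B\Gamma^+$ for
some perfect, torsion-free, virtually polycyclic group $\Gamma$.
\item For any finitely generated abelian groups $A_2,\dots,A_n$ there is a closed
infra-solvmanifold $M$ of positive dimension with $H_1(M;\Z)=0$ and
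$H_i(M;\Z)\cong A_i$ for $2\le i\le n$.
\end{enumerate}
\end{cor}

The restriction to a range of degrees is necessary, since $M$ satisfies
Poincar\'e duality and has Euler characteristic zero. The word ``virtually'' is
necessary too, since a nontrivial solvable group has $H_1\ne 0$. The dimension of
our $M$ is very large compared with $n$, and we do not estimate it. We also do not
decide whether virtually nilpotent groups suffice in Corollary~\ref{c:main}; see
Section~\ref{s:comments}.

\subsection{Outline of the strategy} \label{s:strategy}

We remove the higher homotopy groups of $P_nY$ one at a time. Suppose that
$\pi_m$ is the lowest one. We will show
\begin{itemize}
\item[(i)] {\it The module $\pi_m$ embeds in a $\pi_1$-module $I$, still finitely
generated over $\Z$, in which its $k$-invariant vanishes.}
\end{itemize}
The inclusion then comes from a class $u\in H^m(P_nY;I)$. The fibration with
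fiber $K(I,m-1)$ classified by $u$ removes $\pi_m$, at the price of a new
homotopy group in degree $m-1$. Unfortunately it also changes the homology.

To prevent this we replace $I$ by $I\otimes W^{\otimes n}$. Here $W$ is a
\emph{null lattice} for an auxiliary group $T$: it has a primitive invariant
vector, but its first $n$ tensor powers have no coinvariants. The invariant vector
carries $u$ over to the larger module, and the absence of coinvariants gives
\begin{itemize}
\item[(ii)] {\it The reduced homology of $K(I\otimes W^{\otimes n},m-1)$ has no
$T^n$-homology in total degrees at most $n$.}
\end{itemize}
The homology of $T$ itself must not contribute either, so we need
\begin{itemize}
\item[(iii)] {\it There is an $n$-acyclic, torsion-free, virtually polycyclic
group $T$ with a null lattice.}
\end{itemize}

Statement (iii) is essentially a case of Theorem~\ref{t:main}, and so the plan
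looks circular. The way out is that an $n$-acyclic \emph{space} with a null
lattice is easy to produce. In a high power of such a space, each factor can use
the other factors in place of $T^n$. The homotopy groups of all the factors can
then be lowered simultaneously, with no auxiliary group.

\begin{remark}
Several ingredients adapt known ideas. Statement (i) is an integral relative of
Donkin's results on locally finite representations of polycyclic groups \cite{Do};
we give a direct proof. The weight count in Lemma~\ref{l:weights} is of the kind
used by Quillen in \cite{Qu}. Vanishing theorems with polynomial functors as
coefficients are familiar for general linear groups \cite{Bet}. Torsion is removed
by the method of Auslander and Kuranishi \cite{AK}.
\end{remark}

\subsection{Outline of the contents}

Section~1 fixes notation and collects the standard facts that we use. In Section~2
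we prove the vanishing theorem behind (ii) and construct a perfect group with a
null lattice. Section~3 proves (i) and is independent of Section~2. Statement (iii)
is Theorem~\ref{t:acyclic} in Section~4. Section~5 concludes the proof.

\section{Notations and basic facts}

An integer $n\ge1$ is fixed from now on. Spaces are connected and have the homotopy
type of CW complexes. A space is of \emph{polycyclic type} if it satisfies
condition (a) of Theorem~\ref{t:main}. A \emph{lattice} is a finitely generated
free abelian group. A module over a group is \emph{small} if it is finitely
generated over $\Z$. Coinvariants are denoted by a subscript.

\subsection{Virtually polycyclic groups} \label{s:poly}

These groups are closed under subgroups, quotients and extensions. Let $\Gamma$ be
one of them. We use the following facts.
\begin{itemize}
\item[(P1)] $\Gamma$ has a torsion-free solvable normal subgroup of finite index.
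If $\Gamma$ is infinite, it has a nontrivial normal subgroup which is a lattice
\cite{Seg}.
\item[(P2)] The ring $\Z\Gamma$ is noetherian \cite{Hall}. Hence homology and
cohomology with small coefficients are finitely generated, and $H^k(\Gamma;-)$
commutes with direct limits.
\item[(P3)] For a finite module $A$ and $k\ge1$, every class in $H^k(\Gamma;A)$
restricts to zero on some subgroup of finite index. That is, $\Gamma$ is good in
the sense of Serre \cite[I.2.6]{Ser}.
\item[(P4)] If $\Gamma$ is torsion-free, then $B\Gamma$ has the homotopy type of a
closed infra-solvmanifold \cite{AJ, Ba}.
\end{itemize}

An extension of $\Gamma$ by a lattice is torsion-free if and only if its class is
nonzero on every subgroup of prime order.

\begin{lemma}[cf.~\cite{AK}] \label{l:kappa}
There are a $\Gamma$-lattice $R$ and a class $\kappa\in H^2(\Gamma;R)$ which is
nonzero on every subgroup of prime order.
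\end{lemma}

\begin{proof}
Let $Q$ be a finite quotient of $\Gamma$ with torsion-free kernel. Choose an exact
sequence
\[
 0\to R\to (\Z Q)^a\to \Z Q\to\Z\to 0
\]
and let $\kappa\in H^2(Q;R)$ be its class. For a subgroup $C\subset Q$ the two
middle terms are free over $\Z C$. The connecting maps in Tate cohomology therefore
give an isomorphism $\Z/|C|=\hat H^0(C;\Z)\to H^2(C;R)$, which sends $1$ to
$\kappa|_C$. Finite subgroups of $\Gamma$ inject into $Q$, so the pullback of
$\kappa$ to $\Gamma$ has the required property.
\end{proof}

\subsection{$n$-acyclic maps} \label{s:acyc}

By the Serre spectral sequence, a composite of $n$-acyclic maps is $n$-acyclic.
For the same reason an $n$-acyclic map $f:X\to Y$ induces, for any local
coefficients on $Y$, isomorphisms on homology in degrees at most $n$ and a
surjection in degree $n+1$.

Such a map is onto on $\pi_1$. The kernel is a quotient of the fundamental group of
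the fiber, so it is perfect, and $f$ factors through the corresponding plus
construction $X^+$. Whitehead's theorem on the universal covers shows that
$X^+\to Y$ is an isomorphism on $\pi_i$ for $i\le n$. We refer to \cite{HH} for the
plus construction. In particular, the homotopy fiber of $X\to X^+$ is acyclic.

\subsection{The fibration attached to a class}

Let $\pi=\pi_1Y$, let $J$ be a $\pi$-module and let $u\in H^m(Y;J)$ with $m\ge 2$.
The class $u$ is represented by a map $Y\to E\pi\times_\pi K(J,m)$ over $B\pi$.
Pulling back the fiberwise path fibration gives a fibration
\begin{equation} \label{e:Yu}
 K(J,m-1)\to Y(u)\to Y .
\end{equation}
The group $\pi$ acts on the homology of the fiber through its action on $J$. Up to
sign, the connecting map is the restriction $u_*:\pi_mY\to J$ of $u$ to spheres.
If $Y=B\pi$ and $m=2$, then $Y(u)$ is the classifying space of the extension of
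$\pi$ by $J$ defined by $u$.

For a space with finitely many nonzero homotopy groups, define its
\emph{complexity} by
\[
 c(Y)=\sum_{i\ge2,\ \pi_iY\ne0}2^i .
\]
Thus $c(Y)=0$ means that $Y$ is aspherical. The complexity is unchanged when $Y$ is
replaced by a power of itself, or multiplied by an aspherical space.

\begin{lemma} \label{l:drop}
Let $Y$ be of polycyclic type with $0<c(Y)<\infty$, and let $m\ge2$ be minimal with
$\pi_mY\neq0$. Suppose that $J$ is small and that $u_*:\pi_mY\to J$ is injective.
Then $Y(u)$ is of polycyclic type and $c(Y(u))<c(Y)$.
\end{lemma}

\begin{proof}
The homotopy sequence of \eqref{e:Yu} gives $\pi_mY(u)=0$ and an extension
\[
 0\to \coker u_*\to\pi_{m-1}Y(u)\to\pi_{m-1}Y\to 0 .
\]
All other homotopy groups are unchanged. So the term $2^m$ of $c(Y)$ is lost, and
at most the term $2^{m-1}$ is gained.
\end{proof}

\subsection{Polynomial functors}

Let $\Phi$ be a functor from lattices to abelian groups, or to modules over a
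group, with $\Phi(0)=0$. Its cross effect $\Cr_d\Phi(V_1,\dots,V_d)$ is the common
kernel of the $d$ maps from $\Phi(V_1\oplus\dots\oplus V_d)$ which forget one
summand. It is a natural direct summand \cite{EM}. We call $\Phi$
\emph{polynomial of degree $\le d$} if $\Cr_{d+1}\Phi=0$. In this paper the
condition $\Phi(0)=0$ is always part of the term.

If $\Phi$ has degree $\le d$, then $\Cr_d\Phi$ is additive in each variable, so
\begin{equation} \label{e:cr}
 \Cr_d\Phi(V_1,\dots,V_d)\cong V_1\otimes\dots\otimes V_d\otimes
 \Cr_d\Phi(\Z,\dots,\Z).
\end{equation}
The bound on the degree is inherited by quotients, and by composites with additive
functors on either side.

For pointed connected spaces $X_1,\dots,X_s$ and $b\ge1$ there is a natural
splitting
\begin{equation} \label{e:smash}
 H_b(X_1\times\dots\times X_s)=\bigoplus_{\emptyset\ne S\subset\{1,\dots,s\}}
 \tilde H_b\Big(\bigwedge_{i\in S}X_i\Big).
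\end{equation}
The summand indexed by $S$ vanishes if $|S|>b$, because the smash product is
$(|S|-1)$-connected. Taking $X_i=K(A\otimes V_i,j)$ and $s=b+1$, we get

\begin{lemma} \label{l:EM}
For an abelian group $A$ and $b,j\ge1$, the functor
$V\mapsto H_b(K(A\otimes V,j);\Z)$ is polynomial of degree $\le b$.
\end{lemma}

\section{Null lattices}

\subsection{A vanishing theorem}

\begin{defn}
A null lattice for a group $\pi$ is a $\pi$-lattice $W$, together with a primitive
invariant vector $e\in W$, such that
\[
 (W^{\otimes d})_\pi=0\qquad\text{for } 1\le d\le n .
\]
\end{defn}

A null lattice remains null after pullback along a surjection of groups. Since $e$
is primitive, the map $a\mapsto a\otimes e$ embeds any abelian group $A$ in
$A\otimes W$.

\begin{lemma} \label{l:H0}
If $W$ is a null lattice for $\pi$ and $\Phi$ is polynomial of degree $\le n$, then
$\Phi(W)_\pi=0$.
\end{lemma}

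\begin{proof}
We use induction on a bound $d\le n$ for the degree. For $d=0$ the functor is zero.
For $d\ge1$ the sum map $V^{\oplus d}\to V$ gives a natural transformation
\[
 \Cr_d\Phi(V,\dots,V)\subset\Phi(V^{\oplus d})\to\Phi(V).
\]
Let $\Psi$ be its cokernel. When $V=V_1\oplus\dots\oplus V_d$, the inclusions
$V_i\subset V$ give a section of the sum map, so the image contains
$\Cr_d\Phi(V_1,\dots,V_d)$. Hence $\Cr_d\Psi=0$, and $\Psi(W)_\pi=0$ by induction.
By \eqref{e:cr} there is an exact sequence
\[
 (W^{\otimes d})_\pi\otimes\Cr_d\Phi(\Z,\dots,\Z)\to\Phi(W)_\pi\to\Psi(W)_\pi ,
\]
and both ends vanish.
\end{proof}

With several independent null lattices, each one gives one more degree of
vanishing.

\begin{prop} \label{p:vanish}
Let $X,Y_1,\dots,Y_r$ be spaces and let $W_i$ be a null lattice for $\pi_1Y_i$.
Let $\Phi$ be a polynomial functor of degree $\le n$ with values in
$\pi_1X$-modules. Then
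\[
 H_a\big(X\times Y_1\times\dots\times Y_r;\
 \Phi(W_1\otimes\dots\otimes W_r)\big)=0\qquad\text{for } a<r .
\]
\end{prop}

\begin{proof}
There is nothing to prove for $r=0$. For $r\ge1$ set
\[
 \Phi_b(V)=H_b\big(Y_r;\Phi(V\otimes W_r)\big).
\]
Each $\Phi_b$ is again polynomial of degree $\le n$, with values in
$\pi_1X$-modules. Lemma~\ref{l:H0}, applied to $\Phi(V\otimes-)$, shows that
$\Phi_0=0$. The projection which forgets $Y_r$ has a Serre spectral sequence with
\[
 E^2_{a,b}=H_a\big(X\times Y_1\times\dots\times Y_{r-1};\
 \Phi_b(W_1\otimes\dots\otimes W_{r-1})\big).
\]
This group vanishes for $b=0$, and by induction it vanishes for $a<r-1$. So it
vanishes whenever $a+b<r$.
\end{proof}

\subsection{Existence}

\begin{lemma} \label{l:weights}
There is a nonzero lattice $L$ with an action of a finitely generated abelian group
$U$ such that $(L^{\otimes d})_U=0$ for $1\le d\le n$. Moreover $(L^\vee)_U=0$,
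where $L^\vee=\Hom(L,\Z)$.
\end{lemma}

\begin{proof}
Put $f=n+1$ and let $p$ be a prime. Let $\alpha$ generate the group of elements of
norm one in $\F_{p^f}$, which has order $(p^f-1)/(p-1)$. Multiplication by $\alpha$
is an element of $SL_f(\F_p)$. Lift it to $g_p\in SL_f(\Z)$.

Modulo $p$, the eigenvalues of $g_p^{\otimes d}$ are of the form $\alpha^N$, where
$N$ is a sum of $d$ powers of $p$. Suppose that $\alpha^N=1$. Then $(p-1)N$ is a
positive multiple of $p^f-1$ whose digit sum in base $p$ is at most $(p-1)d$.
But every positive multiple of $p^f-1$ has digit sum at least $(p-1)f$. Indeed,
adding up its blocks of $f$ digits gives another positive multiple without
increasing the digit sum, and repeating this leads to $p^f-1$. Hence $d\ge f$.

It follows that for $1\le d\le n$ the group
\[
 C_{p,d}=\coker(g_p^{\otimes d}-1)
\]
is finite of order prime to $p$. Let $\Sigma$ consist of the prime $2$ and the primes
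dividing $|C_{2,1}|\cdots|C_{2,n}|$. Let $U=\Z^\Sigma$ act on
$L=\bigotimes_{p\in\Sigma}\Z^f$, the generator indexed by $p$ acting by $g_p$ on
its own factor. Then
\[
 (L^{\otimes d})_U=\bigotimes_{p\in\Sigma}C_{p,d}=0,
\]
since no prime divides the orders of all the factors.

Finally, $L_U=0$ and $\Z U$ is commutative. By Nakayama's lemma, $L$ is annihilated
by an element of $\Z U$ of augmentation one. Its image under $u\mapsto u^{-1}$
annihilates $L^\vee$, so $(L^\vee)_U=0$.
\end{proof}

\begin{prop} \label{p:G}
There is a perfect, torsion-free, virtually polycyclic group $G$ with a null
lattice.
\end{prop}

\begin{proof}
Take $L$ and $U$ as in Lemma~\ref{l:weights}, and let $k=\max\{5,n+1\}$. Let
$U_0\subset U^k$ be the kernel of the product map $U^k\to U$. With $\mathfrak A_k$
the alternating group, the group $H=U_0\rtimes\mathfrak A_k$ acts on
$\Lambda=L^{\oplus k}$. The group $U_0$ is generated by the elements with two
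entries $u,u^{-1}$ and all others trivial. These lie in $[U_0,\mathfrak A_k]$,
since $\mathfrak A_k$ is doubly transitive. So $H$ is perfect.

For $1\le d\le n$ the $U_0$-module $\Lambda^{\otimes d}$ is a direct sum of modules
$L_{i_1}\otimes\dots\otimes L_{i_d}$, where $L_i$ is the $i$-th copy of $L$. Choose
$j\notin\{i_1,\dots,i_d\}$. The elements with entries $u$ at $i_1$ and $u^{-1}$ at
$j$ form a copy of $U$, which acts only on the factors $L_{i_1}$. Therefore
\begin{equation} \label{e:Lambda}
 (\Lambda^{\otimes d})_H=0\qquad(1\le d\le n).
\end{equation}
In the same way $(\Lambda^\vee)_H=0$. Hence the virtually polycyclic group
$G_0=\Lambda^\vee\rtimes H$ is perfect.

Let $G_0$ act on $W=\Z e\oplus\Lambda$ as follows. The vector $e$ is fixed, $H$ acts
on $\Lambda$ as before, and $\varphi\in\Lambda^\vee$ sends $v\in\Lambda$ to
$v+\varphi(v)e$. By \eqref{e:Lambda}, the group $(W^{\otimes d})_H$ is generated by
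$e^{\otimes d}$ for $1\le d\le n$. Choose $v$ and $\varphi$ with $\varphi(v)=1$.
Then
\[
 e^{\otimes d}=\varphi\cdot(v\otimes e^{\otimes(d-1)})-v\otimes e^{\otimes(d-1)}.
\]
So $W$ is a null lattice for $G_0$.

It remains to remove the torsion. By Lemma~\ref{l:kappa} there is a torsion-free
extension $G_1$ of $G_0$ by a lattice $R$. Let $N\subset G_1$ be a solvable normal
subgroup of finite index containing $R$, and let $l$ be its derived length. The
group $G_1/N$ is a quotient of $G_0$, so it is perfect. Thus $N$ maps onto every
solvable quotient of $G_1$, and the derived series satisfies
$G_1^{(l)}=G_1^{(l+1)}$. The group $G=G_1^{(l)}$ is perfect and torsion-free. It maps
onto $G_0^{(l)}=G_0$, so $W$ is a null lattice for $G$.
\end{proof}

\section{Splitting $k$-invariants}

Every cohomology class of positive degree dies in a coinduced module. The point of
this section is that, over a virtually polycyclic group, a small module is enough.

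\subsection{Killing cohomology in small modules}

\begin{lemma} \label{l:transl}
Let $N=\Z^r$ act on $\Q[x_1,\dots,x_h]$, where $h\ge r$, with the $i$-th generator
$t_i$ translating $x_i$ by one. For every finite dimensional $\Q N$-module $V$,
\[
 H^b(N;V\otimes\Q[x_1,\dots,x_h])=0\qquad\text{for } b\ge1 .
\]
\end{lemma}

\begin{proof}
On $V\otimes\Q[x_1]$ write $t_1=g\otimes\tau$. Choose a nonzero polynomial $\phi$
with $\phi(g^{-1})=0$. On the cokernel of $t_1-1$ the operators $1\otimes\tau$ and
$g^{-1}\otimes1$ agree, so $1\otimes\phi(\tau)$ acts there as zero. But $\phi(\tau)$
is a power of $\tau-1$ times an invertible operator, so it is surjective on
$\Q[x_1]$. Hence the cokernel of $t_1-1$ vanishes.

The kernel $V_1$ of $t_1-1$ consists of the polynomial maps $v$ with
$g\,v(x+1)=v(x)$. Such a map is determined by $v(0)$, so $V_1$ is finite
dimensional. The group in question is thus
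$H^b(N/\langle t_1\rangle;V_1\otimes\Q[x_2,\dots,x_h])$, and we conclude by
induction on $r$.
\end{proof}

\begin{prop} \label{p:efface}
Let $\Gamma$ be virtually polycyclic, $A$ a small $\Gamma$-module and $k\ge1$.
There is an injection $A\to I$ of small $\Gamma$-modules which induces the zero map
on $H^k(\Gamma;-)$.
\end{prop}

\begin{proof}
We use induction on the Hirsch length of $\Gamma$.

If $\Gamma$ is finite, or if $A$ is finite, all of $H^k(\Gamma;A)$ restricts to zero
on some subgroup $\Gamma'$ of finite index; in the second case this is (P2) and
(P3). By Shapiro's lemma we can take for $I$ the module coinduced from $\Gamma'$.
A general $A$ embeds in $(A/A_{\rm tors})\oplus(A/qA)$, where $q$ is the exponent of
$A_{\rm tors}$. So we may assume that $\Gamma$ is infinite and $A$ is a lattice.

It is now enough to find an injection $A\to I$ of small modules which is zero on
$H^k(\Gamma;-)\otimes\Q$. Indeed, $A$ still embeds in $I/I_{\rm tors}$. The image of
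$H^k(\Gamma;A)$ there is finite by (P2), and we compose with multiplication by its
exponent.

Choose a nontrivial normal lattice $N\subset\Gamma$ and put $Q=\Gamma/N$. By
induction there is an injection $N\to B$ of small $Q$-modules which kills the
extension class in $H^2(Q;N)$. We obtain a homomorphism $\Gamma\to B\rtimes Q$ which
extends this injection. After dividing $B$ by its torsion, $\Gamma$ acts on a lattice
$B$ by affine maps, and $N$ acts faithfully by translations.

The polynomials on $B$ of degree at most $d$ with integer coefficients form a
$\Gamma$-lattice $O_d$. By Lemma~\ref{l:transl},
\[
 \varinjlim_d H^b(N;A\otimes O_d\otimes\Q)=0\qquad(b\ge1).
\]
Since $H^*(N;A\otimes\Q)$ is finite dimensional, for large $d$ the injection
\[
 A\to A\otimes O_d,\qquad a\mapsto a\otimes 1,
\]
is zero on $H^b(N;-\otimes\Q)$ for all $b\ge1$. It is then zero on the rows $b\ge1$
of the rational Hochschild--Serre spectral sequence. So on $H^k(\Gamma;-\otimes\Q)$
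it maps the filtration step $F^i$ into $F^{i+1}$ for every $i<k$.

Composing $k$ injections of this kind, we get an injection of lattices $A\to A'$
under which $H^k(\Gamma;A\otimes\Q)$ lands in $F^k$. This is the image of
$H^k(Q;(A')^N)\otimes\Q$ under inflation. By induction there is an injection
$(A')^N\to I'$ of small $Q$-modules which is zero on $H^k(Q;-)$. Let $I$ be the
pushout of $A'$ and $I'$ along $(A')^N$. Then $A\to A'\to I$ is injective and is zero
on $H^k(\Gamma;-)\otimes\Q$.
\end{proof}

\subsection{The splitting principle}

\begin{cor} \label{c:split}
Let $Y$ be of polycyclic type, let $m\ge2$, and suppose that $\pi_iY=0$ for
$1<i<m$. There are a small $\pi_1Y$-module $I$ and a class $u\in H^m(Y;I)$ such
that $u_*:\pi_mY\to I$ is injective.
\end{cor}

\begin{proof}
Put $\pi=\pi_1Y$. The spectral sequence of the universal cover gives an exact
sequence, natural in $I$,
\[
 H^m(Y;I)\to\Hom_\pi(\pi_mY,I)\xrightarrow{\ \partial\ }H^{m+1}(\pi;I).
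\]
By Proposition~\ref{p:efface} there is an injection $\iota:\pi_mY\to I$ of small
modules which is zero on $H^{m+1}(\pi;-)$. Then
$\partial\iota=\iota_*\partial(\mathrm{id})=0$, so $\iota=u_*$ for some $u$.
\end{proof}

\section{$n$-acyclic groups}

\subsection{Lowering homotopy groups in a power}

Let $Y$ be a space with a null lattice $(W,e)$ for $\pi_1Y$. Let $u\in H^m(Y;I)$
with $m\ge2$, and put $s=2n$. Write $I_i$, $W_i$, $u_i$ for the pullbacks to $Y^s$
from the $i$-th factor. Define
\begin{equation} \label{e:power}
\begin{split}
 J&=\bigoplus_{i=1}^sJ_i,\qquad J_i=I_i\otimes\bigotimes_{j\ne i}W_j,\\
 \hat u&=\sum_{i=1}^s u_i\otimes e^{\otimes(s-1)}\in H^m(Y^s;J).
\end{split}
\end{equation}
If $I$ is small, so is $J$. If $u_*$ is injective, so is $\hat u_*$.

\begin{prop} \label{p:power}
If $Y$ is $n$-acyclic, then so is $Y^s(\hat u)$.
\end{prop}

\begin{proof}
Consider the Serre spectral sequence
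\[
 E^2_{a,b}=H_a\big(Y^s;H_b(K(J,m-1))\big)\ \Longrightarrow\ H_{a+b}(Y^s(\hat u)).
\]
By the K\"unneth formula, $E^2_{a,0}=0$ for $1\le a\le n$. It suffices to show that
$E^2_{a,b}=0$ for $1\le b\le n$ and $a<n$.

By \eqref{e:smash}, the coefficient module is the direct sum of the modules
\[
 D_S=\tilde H_b\Big(\bigwedge_{i\in S}K(J_i,m-1)\Big),\qquad 1\le|S|\le b .
\]
Fix $S$. For $i\in S$ let $A_i=I_i\otimes\bigotimes_{j\in S\setminus\{i\}}W_j$,
a module over $\pi_1(Y^S)$, and set
\[
 \Phi(V)=\tilde H_b\Big(\bigwedge_{i\in S}K(A_i\otimes V,m-1)\Big).
\]
This is a direct summand of $H_b(K((\bigoplus A_i)\otimes V,m-1))$, so it is
polynomial of degree $\le n$ by Lemma~\ref{l:EM}. We have
\[
 D_S=\Phi\Big(\bigotimes_{j\notin S}W_j\Big),
\]
and there are $s-|S|\ge n$ indices outside $S$. Proposition~\ref{p:vanish} with
$X=Y^S$ gives $H_a(Y^s;D_S)=0$ for $a<n$.
\end{proof}

\subsection{The auxiliary group}

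\begin{thm} \label{t:acyclic}
There is a torsion-free virtually polycyclic group $T$ which has a null lattice and
for which $BT$ is $n$-acyclic.
\end{thm}

\begin{proof}
Let $G$ and $(W,e)$ be as in Proposition~\ref{p:G}. Consider the class $\mathcal C$
of $n$-acyclic spaces $Y$ of polycyclic type and finite complexity, equipped with a
surjection $\pi_1Y\to G$. Each of them carries the null lattice $W$.

The class $\mathcal C$ is not empty. The space $BG^+$ is simply connected and has
finitely generated homology groups, so its homotopy groups are finitely generated.
The homotopy fiber $F$ of $BG\to BG^+$ is therefore of polycyclic type. It is
acyclic, and $\pi_1F$ maps onto $G$. Hence $P_nF\in\mathcal C$.

Suppose that $Y\in\mathcal C$ and $c(Y)>0$. Choose $u$ by Corollary~\ref{c:split}
for the lowest nonzero higher homotopy group. By Proposition~\ref{p:power} and
Lemma~\ref{l:drop}, the space $Y^s(\hat u)$ is $n$-acyclic, of polycyclic type, and
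of smaller complexity than $Y$. Its fundamental group maps onto $G$ through the
first factor, so it lies in $\mathcal C$. It follows that $\mathcal C$ contains an
aspherical space $BT_1$.

Apply \eqref{e:power} once more, to $Y=BT_1$ and the class $\kappa\in H^2(T_1;R)$ of
Lemma~\ref{l:kappa}. We obtain $BT\in\mathcal C$, where $T$ is the extension of
$T_1^s$ by the lattice $J$ with class $\hat\kappa$.

To see that $T$ is torsion-free, let $t=(t_1,\dots,t_s)\in T_1^s$ have prime order,
with $t_i\ne1$. Since $G$ is torsion-free, every $t_j$ acts trivially on $W$. So a
linear form on $W$ with value $1$ on $e$ gives a $\langle t\rangle$-equivariant map
$J\to J_i\to R$. It takes $\hat\kappa|_{\langle t\rangle}$ to
$\kappa|_{\langle t_i\rangle}$, which is nonzero. Thus $\hat\kappa$ is nonzero on
every subgroup of prime order.
\end{proof}

Note that $T\ne1$, because $W\ne0$ and $W_T=0$.

\section{Conclusion of the proof of Theorem~\ref{t:main}}

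Fix $T$ and $(W,e)$ as in Theorem~\ref{t:acyclic}. The group $T^n$ acts on
$W^{\otimes n}$ factor by factor. For a space $Y$ and a class $u\in H^m(Y;I)$ with
$m\ge2$, put
\[
 Y[u]=(Y\times BT^n)(u\otimes e^{\otimes n}),
\]
where the class has coefficients in $I\otimes W^{\otimes n}$.

\subsection{The first cases}

Three examples show how the induction runs. They are not used in the proof.

For $Y=K(\Z,2)$ and $u$ the fundamental class, one step is enough. The space $Y[u]$
is aspherical, with fundamental group
$(W^{\otimes n}/\Z e^{\otimes n})\rtimes T^n$.

For $Y=K(\Z,3)$ the same step produces a space with $\pi_1=T^n$ and
$\pi_2=W^{\otimes n}/\Z e^{\otimes n}$. A second step, with a new copy of $T^n$,
gives an aspherical space.

Now let $Y=P_3S^2$ and $n\ge4$. The first step removes $\pi_2$ and leaves
$\pi_3=\Z$. Its $k$-invariant is the square of the class of degree two. This has
infinite order in the cohomology of the new fundamental group, so it survives on
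every subgroup of finite index. Here the modules of polynomial functions in
Proposition~\ref{p:efface} come into play.

\subsection{Proof of the main theorem by reduction to aspherical spaces}

\begin{prop} \label{p:step}
For every $Y$ and $u$ as above, the projection $Y[u]\to Y$ is $n$-acyclic.
\end{prop}

\begin{proof}
Its homotopy fiber is fibered over $BT^n$ with fiber
$K(I\otimes W^{\otimes n},m-1)$, and $T^n$ acts trivially on $I$. In the Serre
spectral sequence of this fibration, $E^2_{a,0}=0$ for $1\le a\le n$ because $BT$
is $n$-acyclic. For $1\le b\le n$ and $a<n$ we have $E^2_{a,b}=0$ by
Lemma~\ref{l:EM} and Proposition~\ref{p:vanish}, applied with $X$ a point and
$r=n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Assume (a). Consider the spaces $X$ of polycyclic type and finite complexity which
admit an $n$-acyclic map to $P_nY$. The space $P_nY$ is one of them. Choose $X$ with
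$c(X)$ minimal.

If $c(X)>0$, choose $u$ by Corollary~\ref{c:split} for the lowest nonzero higher
homotopy group of $X$. Then $X[u]\to X\to P_nY$ is $n$-acyclic by
Proposition~\ref{p:step}. By Lemma~\ref{l:drop}, applied to $X\times BT^n$, the space
$X[u]$ is of polycyclic type and $c(X[u])<c(X)$. This contradicts minimality. So
$X=B\Gamma_1$ with $\Gamma_1$ virtually polycyclic.

Let $\kappa\in H^2(\Gamma_1;R)$ be the class of Lemma~\ref{l:kappa}. Then
$X[\kappa]=B\Gamma$, where $\Gamma$ is an extension of $\Gamma_1\times T^n$ by the
lattice $R\otimes W^{\otimes n}$. The map $B\Gamma\to P_nY$ is again $n$-acyclic.
Since $T$ is torsion-free, a subgroup $C\subset\Gamma_1\times T^n$ of prime order
lies in $\Gamma_1$. Then $R\otimes e^{\otimes n}$ is a direct summand of
$R\otimes W^{\otimes n}$ as a $C$-module, so the extension class is nonzero on $C$.
Hence $\Gamma$ is torsion-free. It is nontrivial because it maps onto $T$. By (P4),
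$B\Gamma$ has the homotopy type of a closed infra-solvmanifold of positive
dimension. This proves (b).

Assume (b). Then $\pi_1Y$ is a quotient of $\pi_1M$, so it is virtually polycyclic.
The kernel $N$ is virtually polycyclic too. By Section~\ref{s:acyc}, the universal
cover $\tilde Y$ satisfies
\[
 H_i(\tilde Y;\Z)\cong H_i(M;\Z[\pi_1Y])\cong H_i(N;\Z)\qquad(i\le n).
\]
These groups are finitely generated by (P2). Since $n$ is arbitrary, Serre's theorem
shows that all homotopy groups of $\tilde Y$ are finitely generated. This proves (a).
\end{proof}

\subsection{Comments on groups of polynomial growth} \label{s:comments}

It is natural to ask how much further the class of groups can be reduced. Finitely
generated virtually abelian groups are not enough. Their real cohomology is
represented by invariant constant forms on Euclidean space, so their Massey products
vanish, while there are simply connected finite complexes with nontrivial real
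Massey products. One case lies in between.

\begin{question}
Does Corollary~\ref{c:main}~(1) hold with finitely generated virtually nilpotent
groups?
\end{question}

Our method cannot answer this. In such a group, a subgroup of finite index acts
unipotently on every lattice which is a quotient of two normal subgroups. Suppose
that a subgroup of finite index in $T$ acts unipotently on a nonzero lattice $W$.
Then $W\otimes\Q$ has a nonzero quotient on which $T$ acts through a finite group.
This quotient carries an invariant positive definite form, so
$(W^{\otimes2})_T\ne0$. Thus $W$ cannot be a null lattice when $n\ge2$, and a
positive answer would need a substitute for Proposition~\ref{p:vanish}.

\end{document}
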